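# Singularities of convex hypersurfaces under stochastic mean curvature flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the shape at extinction of a convex hypersurface in $\mathbb R^{n+1}$ moving by mean curvature with spatially homogeneous normal noise of intensity $\alpha$. First, for $0<|\alpha|<2$ and every initial convex body, the rescaled flow converges almost surely to a unique round cylinder $S^k\times\mathbb R^{n-k}$, $0\le k\le n$. Second, all $n+1$ shapes occur. In particular, the round point theorem of Gage–Hamilton and Huisken fails for every $\alpha\ne0$: a generic convex body collapses to a pair of parallel hyperplanes with positive probability. The sphere is stable for $|\alpha|<2$ and unstable for $|\alpha|>2$.

## 1. Introduction

A basic model for an interface subject to surface tension and random forcing is the motion of a hypersurface in $\mathbb R^{n+1}$ with outer normal velocity
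$$V=-H+\alpha\dot\beta. \tag{1.1}$$
Here $H$ is the mean curvature, $\beta$ is a real Brownian motion and $\alpha\in\mathbb R$. For the graph of a function $X$ this reads
$$dX_t=\sqrt{1+|\nabla X_t|^2}\,\operatorname{div}\Big(\frac{\nabla X_t}{\sqrt{1+|\nabla X_t|^2}}\Big)dt+\alpha\sqrt{1+|\nabla X_t|^2}\circ d\beta_t .$$
For periodic graphs with $n=1$ and $|\alpha|\le\sqrt2$, solutions were constructed in [ESR12], and Gess and Röckner [GR17] characterized them by stochastic variational inequalities. Higher dimensional graphs are treated in [HRR17, DHR21], their long-time behavior in [GGLS24], and other noises in [DG20, WZ26]. For closed hypersurfaces, (1.1) arises as a sharp interface limit up to a random time [Fun99, Web10]. The theory of [LS98] provides global level set solutions, and selection by noise is studied in [DLN01, SY04].

These results do not describe the singularities of the flow. For $\alpha=0$ the first theorem on singularities is that a convex hypersurface shrinks to a round point [GH86, Hui84]; see [LS07] for deterministic forcing. The closest stochastic work is [ACM24], on convex plane curves with an additional nonlocal drift. There, infinite lifetime is proved under a symmetry assumption, and it is pointed out that the available viscosity theory gives no information on spherical asymptotic shapes. To our knowledge, the shape at extinction for (1.1) has not been determined, even for convex curves.

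We solve this problem in every dimension for $0<|\alpha|<2$, a range which includes the nonzero intensities of [GR17]. Let $K_t$ be the evolving convex body, $\rho_t$ its inradius and $T$ its extinction time. We prove that almost surely there are a point $x_*$, an integer $k$ and a subspace $E$ of dimension $k+1$ such that
$$\frac{K_t-x_*}{\rho_t}\longrightarrow\{x\in E:|x|\le1\}\times E^\perp\qquad(t\uparrow T) \tag{1.2}$$
locally in Hausdorff distance (Theorem 4). No smoothness, symmetry or pinching of $K_0$ is assumed. The round point $k=n$ always has positive probability, but every other value of $k$ occurs as well (Theorem 12). The case $k=0$ is a collision of two sheets, which cannot happen in deterministic mean convex flow [Whi03]. With noise it has positive probability for generic initial data and every $\alpha\neq0$. Finally, the sphere loses its stability at $|\alpha|=2$. A different noise threshold, for $C^{1,1}$ bounds, appears in [GG19].

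Informally, the mechanism is as follows. In the clock $d\tau=dt/r^2$, the radius of a shrinking cylinder $S^k\times\mathbb R^{n-k}$ behaves like $r\approx e^{-(k+\alpha^2/2)\tau}$, the term $\alpha^2/2$ being an Itô correction. A perturbation quadratic in the axial variable has relative size
$$e^{k\tau}r\approx e^{-\alpha^2\tau/2},$$
while an elliptic deformation of the cross-section has relative size
$$e^{-(k+2)\tau}/r\approx e^{(\alpha^2/2-2)\tau}.$$
The first mode is neutral for $\alpha=0$, which makes the uniqueness of cylindrical blowups delicate [CM15]. Noise stabilizes it, and destabilizes the second mode when $|\alpha|>2$.

We use no monotonicity formula and no curvature bound for the rough flow. The proof combines three ingredients:

- an improvement of flatness, in the spirit of [Sav07, Wan13], whose constants do not involve $\dot\beta$;
- a nested family of convex sets containing all candidates for the singular point, which is not adapted to the noise;
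- Lévy's zero-one law, which turns the stability of cylinders into a global statement.

We do not decide stability at $|\alpha|=2$, nor classify singularities for $|\alpha|\ge2$.

### 1.1. Notation

Let $n\ge1$ and let $B_s$ be the closed ball of radius $s$ about $0$. A *convex body* is a compact convex subset of $\mathbb R^{n+1}$ with interior points. It is *smooth* if its boundary is $C^\infty$ with positive curvatures. We write $h$ for its support function on $S^n$ and $R[h]=\nabla^2h+hI$, so that $H=\operatorname{tr}R[h]^{-1}$. The signed distance
$$d(x)=\min_{\theta\in S^n}\big(h(\theta)-x\cdot\theta\big)$$
is concave and $1$-Lipschitz. We put $u=-d$ and $\rho=\max d$.

For $0\le k\le n$, a *frame* consists of an origin and a subspace $E$ of dimension $k+1$, with coordinates $(y,z)\in E\times E^\perp$. The *section* of $K$ is $K\cap\{z=0\}$, and $\bar h$ is the average over $S^k$ of the support function of the section. We set $D_\Lambda=\{(0,z):|z|\le\Lambda\}$. For $k=0$ we have $S^0=\{\pm1\}$, and for $k=n$ the variable $z$ is absent. Constants $C$ depend only on $n,\alpha$ unless stated otherwise.

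## 2. Convex mean curvature flow with homogeneous normal noise

For convex bodies, (1.1) becomes
$$dh_t=-\operatorname{tr}R[h_t]^{-1}dt+d\xi_t,\qquad \xi=\alpha\beta. \tag{2.1}$$
We interpret this equation by smooth approximation, in accordance with the Stratonovich convention.

**Definition 1.** Let $K_0$ be a convex body and $\xi$ a continuous path with $\xi_0=0$. A family of convex bodies $(K_t)_{t<T}$ is a *solution* of (2.1) if the following hold.

1. Whenever smooth bodies converge to $K_0$ and smooth paths converge locally uniformly to $\xi$, the classical solutions converge to $K_t$, locally uniformly on $[0,T)$.
2. If $T<\infty$, then $\rho_t\to0$ as $t\uparrow T$.

By Lemma 13 there is a unique solution. It depends continuously on the data, preserves inclusions, and satisfies
$$h_t\le h_s+\xi_t-\xi_s\qquad(s\le t<T). \tag{2.2}$$
For $\xi=\alpha\beta$ it is a strong Markov process, invariant under parabolic scaling. If $\alpha\ne0$, then (2.2) gives $T<\infty$ almost surely.

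**Example 2.** The radius of a cylinder $\{|y|\le r\}$, which is a ball if $k=n$, solves
$$dr=-\frac kr\,dt+d\xi. \tag{2.3}$$
Put $\tau=\int_0^t r^{-2}$, $J=e^{k\tau}$ and $b=k+\alpha^2/2$. If $\xi=\alpha\beta$ and $r(0)=1$, Itô's formula gives
$$\log r=\alpha W_\tau-b\tau$$
for a Brownian motion $W$.

**Definition 3.** A solution is *of type $k$* if (1.2) holds for some point $x_*$ and some subspace $E$ of dimension $k+1$.

**Theorem 4.** *Let $0<|\alpha|<2$ and let $K_0$ be any convex body. Almost surely, the solution of (2.1) is of type $k$ for some $k\in\{0,\dots,n\}$. If $K_0$ is smooth, then moreover $K_t\to\{x_*\}$ as $t\uparrow T$.*

We prepare the proof by a sequence of lemmas, in which $\alpha\ne0$ and $k$ are fixed. Lemmas 5–9 are deterministic and their constants do not depend on $\dot\xi$. We therefore work with smooth data and pass to the limit in the resulting bounds. The approximations satisfy the hypotheses with slightly worse numerical constants, which does not affect the arguments.

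We start with an inner barrier.

**Lemma 5.** *There is $C_0=C_0(n)$ with the following property. Let $r$ solve (2.3) on $[0,t_1]$ with $r\ge8\sigma$, where $0<\sigma\le1$. Let $\epsilon\ge0$, $\ell\ge2\sigma+C_0t_1/\sigma$, and*
$$P=\epsilon J(1+|z|^2+C_0t),\qquad F=\sigma\exp\Big(\frac{\sqrt{\sigma^2+|z|^2}-\ell}{\sigma}+\frac{C_0t}{\sigma^2}\Big).$$
*Assume $P^2\le\epsilon\sigma^3$ and $P+|\nabla P|\le\sigma/4$ for $|z|\le\ell+1$. If $d(0,z,0)\ge r(0)-P(z,0)$ for $|z|\le\ell$, then $T>t_1$ and*
$$d(0,z,t)\ge r-P-F\qquad\text{for all }z\text{ and all }t\le t_1 .$$

*Proof.* Put $\varrho=r-P-F$. Since $d$ is $1$-Lipschitz, $d(0,z,0)>\varrho$ for all $z$, and $d>\varrho$ at all times for large $|z|$. Suppose there is a first contact at $(z_0,t_0)$.

There $|\nabla F|\le|\nabla\varrho|\le1$. Since $F\le\sigma$ for $|z|\le\sigma$, it follows that $F\le2\sigma$, $|z_0|\le\ell+1$ and $\varrho\ge\sigma$. The function
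$$h(\theta,t)-\theta_z\cdot z-\varrho(z,t)$$
is nonnegative for $t\le t_0$ and vanishes at some $(\theta,z_0,t_0)$. Its first derivatives give $\theta_z=-\nabla\varrho$ and
$$\frac{kP}{r^2}+C_0\Big(\epsilon J+\frac F{\sigma^2}\Big)=\partial_t(P+F)\le H-\frac kr. \tag{2.4}$$
Its Hessian in $(\theta,z)$ is nonnegative. With $m=2\epsilon J+2F/\sigma^2\ge|D^2\varrho|$, this yields
$$R(v,v)\ge\varrho|v|^2+|v_z|^2/m\qquad(v\perp\theta).$$

If $|\nabla\varrho|\le\frac12$, the form $|v_z|^2$ on $\theta^\perp$ has $n-k$ eigenvalues at least $\frac34$. Hence $H\le k/\varrho+2nm$, and
$$H-\frac kr\le\frac{kP}{r^2}+C(n)\Big(\epsilon J+\frac F{\sigma^2}\Big).$$
If $|\nabla\varrho|>\frac12$, then $F\ge\sigma/4$ and $H\le n/\varrho\le4nF/\sigma^2$. Both cases contradict (2.4) for large $C_0$. Finally, $d(0,0,t)\ge\sigma$ excludes extinction. ∎

We now fix the parameters. Let $\gamma=\gamma_0/50$, with $\gamma_0\in(0,1)$ from Lemma 14. We take $\delta>0$ small in terms of $n,\alpha$, then take $\nu>0$ small, and set
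$$\kappa=\delta^2,\qquad\Gamma=\nu^{-\delta^3},\qquad A=\nu^{-\delta},\qquad\ell=\nu^{-\gamma},\qquad L=\log A.$$
Thus fixed powers of each of $\Gamma,\nu^{-\kappa},A$ are negligible compared with the next member of the list $\Gamma,\nu^{-\kappa},A,\ell$.

Let $r$ solve (2.3) with $r(0)=1$. Let $t_1$ be the time at which $\tau=L$, and put $t_*=\Gamma^{-3}$. We call the path $\xi$ *good* if
$$|\log r+b\tau|\le\log\Gamma\ \text{ on }[0,t_1],\qquad \tfrac12\le r\le2\ \text{ on }[0,t_*].$$
For a good path, $2t_*\le t_1\le C\Gamma^2$, $A^{-C}\le r\le\Gamma$ and $J\le A^C$. Example 2 and the Gaussian maximal inequality give
$$\mathbb P(\alpha\beta\text{ is not good})\le2\nu^{\delta^5/(2\alpha^2)}+2e^{-\Gamma^3/C}. \tag{2.5}$$

A body is *$\nu$-flat* in a frame if its section lies in $B_{1+\nu}$ and
$$d(0,z)\ge1-\nu(1+|z|^2)\qquad(|z|\le\ell). \tag{2.6}$$

To remove the noise from the equation we use the distance function, as in [ES92]. Put $Y=4\Gamma$ and
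$$\phi(\omega,z,t)=u(Y\omega,z,t)-Y+r(t),\qquad(\omega,z)\in S^k\times\mathbb R^{n-k}.$$
This function is convex in $z$. We also set
$$\mathcal L=r^{-2}(\Delta_\omega+k)+\Delta_z .$$

**Lemma 6.** *Let $\xi$ be good. At a point where $d(0,z,t)>0$ and $|\phi|\le m\le\nu^{1/4}$,*
$$\partial_t\phi\ge\frac{k\phi}{r^2}+\frac{\Delta_\omega\phi-kY|\nabla\phi|^2}{(r-\phi)^2}+\Delta_z\phi. \tag{2.7}$$
*If also $N$ is symmetric, $|\nabla\phi|+|N|\le m$ and $\pm(\nabla^2\phi-N)\le0$, then*
$$\pm\big(\partial_t\phi-r^{-2}(\operatorname{tr}_\omega N+k\phi)-\operatorname{tr}_zN\big)\le A^Cm^2. \tag{2.8}$$

*Proof.* The point $(Y\omega,z)$ lies outside $K_t$, so $u$ is smooth there, and $\partial_t\phi=H-k/r$, with $H$ evaluated at the nearest boundary point. The eigenvalues of $D^2u$ are $0$ and $(R_i+u)^{-1}$, where $R_i$ are the principal radii. Hence
$$H=\operatorname{tr}g(D^2u),\qquad g(\lambda)=\frac{\lambda}{1-u\lambda}.$$

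The radial derivative $p=\omega\cdot\nabla_yu$ is positive by convexity. Since $|\nabla u|=1$, we have $0\le1-p\le|\nabla\phi|^2$. On the tangent space $\mathcal T$ of the cylinder $\{|y|=Y\}$,
$$D^2u|_{\mathcal T}=\nabla^2_{\mathcal T}\phi+p\,\Pi/Y,$$
where $\Pi$ projects onto the $k$ angular directions.

Since $g$ is convex, $\operatorname{tr}g(D^2u)\ge\sum_ig(u_{ii})$ in any orthonormal basis. Use $g\ge0$ in the radial direction and $g(\lambda)\ge\lambda$ in the axial directions. In the angular directions use the tangent line of $g$ at $1/Y$, where
$$g(1/Y)=\frac1{r-\phi},\qquad g'(1/Y)=\frac{Y^2}{(r-\phi)^2}.$$
This gives (2.7), and hence (2.8) with the lower sign.

For the upper sign we have $0\le D^2u|_{\mathcal T}\le\tilde N+\Pi/Y$, where $\tilde N$ is $N$ expressed in the metric of $\mathcal T$. The vector $\nabla u$ lies in the kernel of $D^2u$, and projection along it from $(\nabla u)^\perp$ to $\mathcal T$ has norm at most $1/p$. The min-max principle therefore gives
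$$H\le\operatorname{tr}g\big(p^{-2}(\tilde N+\Pi/Y)\big).$$
Expand at $\Pi/Y$. Since $1-u/Y\ge A^{-C}$, the remainder is at most $A^Cm^2$. ∎

**Lemma 7.** *Let $K_0$ be $\nu$-flat and $\xi$ good. Then $T>t_1$, and for $t\le t_1$:*

1. *$\big|u(y,z,t)-|y|+r\big|\le\nu J\Gamma^C(1+|z|^2)$ for $|y|\le Y$ and $|z|\le\ell/2$.*
2. *If $E_0$ is a $(k+1)$-plane through the origin on which $|z|\le|y|/2$, and $\bar h$ refers to the section of $K_0$, then*
$$\max_{E_0}d(\cdot,t)\le r-J(1-\bar h)+A^C\nu^2 .$$
3. *If (2.6) holds with the factor $\nu$ replaced by $\epsilon\in[\nu^2,\nu]$, then $d(0,0,t)\ge r-\epsilon J\Gamma^C$.*

*Proof.* Lemma 5 with $\sigma=\frac18\min r$ gives $T>t_1$, assertion 3, and the upper bound for $u$ in assertion 1.

Let $h_0$ be the support function of the initial section. For each $\omega$, the Hahn–Banach theorem gives $q$ with
$$K_0\subset\{\omega\cdot y+q\cdot z\le h_0(\omega)\}.$$
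By (2.6), $|q|\le3\nu$. Hence
$$\phi(\omega,0,0)\ge1-h_0(\omega)-A^C\nu^2. \tag{2.9}$$

As long as $\phi(\cdot,0,t)\ge-2\nu J$, convexity and the upper bound imply $|\nabla_z\phi(\cdot,0,t)|\le\nu J\Gamma^C$. Also $\Delta_z\phi\ge0$. At a minimum of $\phi(\cdot,0,t)$ over $S^k$, inequality (2.7) then gives
$$\partial_t\phi\ge k\phi/r^2-A^C\nu^2 .$$
Thus $\phi(\cdot,0,t)\ge-\nu J-A^C\nu^2$, which closes the continuity argument. Convexity in $z$ gives $\phi\ge-\nu J\Gamma^C(1+|z|)$. The Lipschitz bound along radial segments completes assertion 1.

For assertion 2, multiply (2.7) at $z=0$ by $e^{-\Xi\phi}$, where $\Xi=kY+4/\min r$, and average over $S^k$. After integration by parts, the terms containing $|\nabla_\omega\phi|^2$ have a nonnegative sum. Thus the average $\mu$ of $(1-e^{-\Xi\phi})/\Xi$ satisfies
$$\dot\mu\ge k\mu/r^2-A^C\nu^2 .$$
Together with (2.9), this shows that the average of $\phi(\cdot,0,t)$ is at least $J(1-\bar h)-A^C\nu^2$.

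For $x\in E_0$ with $|y|\le Y$, assertion 1 gives
$$d(x)\le d(y,0)+|z|\le r-|y|/2+A^C\nu .$$
By concavity, the maximum over $E_0$ is attained at a point with $|x|\le A^C\nu$. For this point, average
$$d(x)\le|x-Y\omega|-Y+r-\phi(\omega,0,t)$$
over $\omega$. The average of $|x-Y\omega|-Y$ is $O(|x|^2)$, which proves assertion 2. ∎

The next lemma linearizes the equation with a polynomial error.

**Lemma 8.** *Let $K_0$ be $\nu$-flat and $\xi$ good. There is a bounded solution of $\partial_t\psi=\mathcal L\psi$ on $S^k\times\mathbb R^{n-k}\times[t_*,t_1]$ with*
$$|\psi(\cdot,t_*)|\le\nu\Gamma^C(1+|z|^2),\qquad|\phi-\psi|\le\nu^{1+\gamma}\quad(|z|\le\ell/8).$$

*Proof.* For $t\le t_*$ and $|z|\le\ell/2$, Lemma 7 gives $|\phi|\le m:=\nu\ell^2\Gamma^C$. Since $0\le D^2u\le1/u$, we have $|\nabla^2\phi|\le A^C$. By interpolation, $|\nabla\phi|^2\le A^Cm$ for $|z|\le\ell/2-1$.

Hence (2.7) and (2.8) give the hypotheses of Lemma 14, with $\Xi=A^C$ and $s^2=t_*$. On balls of radius $\nu^{1/10}$ centered in $\{|z|\le\ell/3\}$, the oscillation of $\phi(\cdot,t_*)$ is therefore at most
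$$A^C\nu^{1-2\gamma+\gamma_0/10}=A^C\nu^{1+3\gamma}.$$

Mollify at this scale and cut off between $|z|=\ell/4$ and $|z|=\ell/3$. The resulting function $\psi_*$ satisfies
$$|\psi_*|\le\nu\Gamma^C(1+|z|^2),\qquad\|\psi_*\|_{C^2}\le\nu^{2/3},$$
and $|\psi_*-\phi(\cdot,t_*)|\le A^C\nu^{1+3\gamma}$ for $|z|\le\ell/4$. Let $\psi$ solve the linear equation with $\psi(t_*)=\psi_*$. Since $\mathcal L$ commutes with rotations and translations, $\|\psi\|_{C^2}\le CJ\nu^{2/3}$.

On $\{|z|\le\ell/4\}$ consider
$$\Psi=J\Big[\nu^{1+2\gamma}(1+t)+\nu^{3/4}\exp\frac{\sqrt{1+|z|^2}-\ell/4+2nt}{\Gamma^3}\Big].$$
Then $(\partial_t-\mathcal L)\Psi\ge\nu^{1+2\gamma}$ and $\|\Psi\|_{C^2}\le A^C\nu^{3/4}$. Moreover, $|\phi-\psi|<\Psi$ on the parabolic boundary, by Lemma 7.

At a first contact of $\phi$ with $\psi\pm\Psi$, inequality (2.8) with $N=\nabla^2(\psi\pm\Psi)$ would give $(\partial_t-\mathcal L)\Psi\le A^C\nu^{4/3}$, which is impossible. Hence $|\phi-\psi|\le\Psi$. Finally, $\Psi\le\nu^{1+\gamma}$ for $|z|\le\ell/8$. ∎

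We call $k$ *admissible* if $k=0$ or $|\alpha|<2$. For admissible $k$ define the positive number
$$c_0=\begin{cases}\alpha^2/2,&k=0,\\ \min\{\alpha^2/2,\;2-\alpha^2/2\},&k\ge1.\end{cases}$$

**Lemma 9.** *Let $k$ be admissible, $K_0$ $\nu$-flat and $\xi$ good. Let $E_0$ be a $(k+1)$-plane through the origin, at angle at most $\frac15$ to $E$. Put $r_1=r(t_1)$ and $\epsilon=\nu^{1+3c_0\delta/4}$.*

*There are a new frame with origin in $E_0$, a number $r'$ and a vector $a$ with the following properties. The frame and $r'$ differ from the old frame and $r_1$ by at most $A^C\nu$. In the new frame, the section of $K_{t_1}$ lies in $B_{r'+\epsilon r_1}$, and*
$$d(0,z,t_1)\ge r'+a\cdot z-\epsilon r_1\big(1+|z/r_1|^2\big)\qquad(|z|\le\ell/10), \tag{2.10}$$
$$\big|\max_{E_0}d(\cdot,t_1)-r'\big|\le\epsilon r_1. \tag{2.11}$$

*Proof.* We have
$$\psi(t_1)=e^{(L-\tau(t_*))(\Delta_\omega+k)}e^{(t_1-t_*)\Delta_z}\psi(t_*),\qquad\Gamma^{-3}\le t_1-t_*\le C\Gamma^2 .$$
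The operator $\Delta_\omega+k$ has eigenvalues $k$ and $0$ on spherical harmonics of degree $0$ and $1$. Its remaining spectrum, absent for $k=0$, lies in $(-\infty,-k-2]$. Taylor expansion in $z$ of the first two components gives
$$\psi(t_1)=-a_0-a\cdot z-\omega\cdot(v+Vz)+O\Big(\nu\Gamma^C\big(e^{kL}|z|^2+\mathbf 1_{k\ge1}e^{-(k+2)L}\big)\Big),$$
with coefficients bounded by $A^C\nu$.

Put $\mathcal E(z)=\epsilon r_1(1+|z/r_1|^2)$. Since the path is good,
$$e^{kL}r_1\le\Gamma e^{-\alpha^2L/2},\qquad e^{-(k+2)L}/r_1\le\Gamma e^{-(2-\alpha^2/2)L}.$$
The remainder is therefore $o(1)\mathcal E(z)$ as $\nu\to0$. The same holds for the error in Lemma 8 and for terms of size $A^C\nu^2\ell^4$.

Take $\{y=v+Vz\}$ as the new axis, and its intersection with $E_0$ as the new origin. Put $r'=r_1+a_0$ and denote the new coordinates by $(y',z')$. On the old cylinder $\{|y|=Y,\ |z|\le\ell/8\}$ we obtain
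$$\big|u-|y'|+r'+a\cdot z'\big|\le\mathcal E(z')/10. \tag{2.12}$$
The Lipschitz bound along radial segments in $\{z'=0\}$ gives the assertion on the section.

For (2.10), let $x$ lie on the new axis with $|z'|\le\ell/10$. Choose $\theta$ with $u(x)=x\cdot\theta-h(\theta)$. Then $u(x+s\theta)=u(x)+s$ for $s\ge0$. Since $\theta$ is a subgradient of $u$, Lemma 7(1) gives $|\theta_{z'}|\le A^C\nu\ell^2$. The ray thus meets the old cylinder at a point with $|y'|\le s$, whose axial coordinate differs from that of $x$ by at most $A^C\nu\ell^2$. Applying (2.12) there proves (2.10).

The lower bound in (2.11) is (2.10) at $z=0$. For $x\in E_0$ with $|x|\le r_1/2$, the bound on the section gives
$$d(x)\le d(y',0)+|z'|\le r'+\epsilon r_1-|y'|/2 .$$
Concavity gives the upper bound on all of $E_0$. ∎

The slope $a$ cannot be removed by changing the frame, and the center of the inscribed ball may move far along the axis. We therefore keep track of all nearly maximal sections at once. Fix a subspace $E_0$ of dimension $k+1$ and define the concave function
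$$\tilde d(\zeta)=\max_{\zeta+E_0}d,\qquad\zeta\in E_0^\perp .$$
We call a body *$\nu$-regular* if there are a compact convex set $Z\subset E_0^\perp$ and a point $\zeta_0\in Z$ with the following property. For each $\zeta\in Z$ there is a frame with origin in $\zeta+E_0$, at angle at most $\frac15-\nu^{1/4}$ to $E_0$, in which:

- **(R1)** the body is $\nu$-flat;
- **(R2)** $\bar h\le1-\nu^{1+\kappa}$, if $\zeta\in\partial Z$;
- **(R3)** (2.6) holds with the factor $\nu^{1+2\kappa}$, if $\zeta=\zeta_0$.

For $k=n$ we have $Z=\{0\}$, and (R2) is void.

**Lemma 10.** *Let $k$ be admissible. If $K_0$ is $\nu$-regular, the solution is of type $k$ with probability at least $1-o(1)$ as $\nu\to0$, uniformly in $K_0$.*

*Proof.* **Step 1: One iteration.** Let $\xi$ be good. Lemma 7 gives, for $t\le t_1$,
$$\tilde d(\zeta_0,t)\ge r-\nu^{1+2\kappa}J\Gamma^C,\qquad\tilde d(\zeta,t)\le r-J\nu^{1+\kappa}+A^C\nu^2\quad(\zeta\in\partial Z).$$
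By concavity,
$$\tilde d(\zeta,t)\le\rho_t-\tfrac12J\nu^{1+\kappa}\qquad(\zeta\notin Z). \tag{2.13}$$
In particular $\tilde d$ is maximal in $Z$, and Lemma 7(2) gives
$$|\rho_t-r|\le A^C\nu. \tag{2.14}$$

Put
$$\nu'=\nu^{1+c_0\delta/2},\qquad s'=\rho_{t_1},\qquad Z'=\{\zeta:\tilde d(\zeta,t_1)\ge s'(1-\nu'/10)\}.$$
Since $\nu'\ll\nu^{1+\kappa}$, inequality (2.13) shows that $Z'\subset Z$. We claim that $K_{t_1}/s'$ is $\nu'$-regular, with the set $Z'/s'$ and the frames of Lemma 9.

Fix $\zeta\in Z'$ and put $g=1-\tilde d(\zeta,t_1)/s'\in[0,\nu'/10]$. Since $d\le s'$ everywhere, (2.10) at $|z|=r_1$ and (2.11) imply $|a|\le2g+3\epsilon$. In units of $s'$, the section therefore lies in $B_{1-g+C\epsilon}$, and
$$d(0,z)\ge1-g-2g|z|-C\epsilon(1+|z|^2).$$
This bound holds for $|z|\le(\nu')^{-\gamma}$, because $s'\le2\Gamma A^{-b}$ and $c_0\le b$ imply $s'(\nu')^{-\gamma}\le\ell/10$.

Now $\epsilon\ll(\nu')^{1+2\kappa}$. This gives (R1). It gives (R2), since $g=\nu'/10$ on $\partial Z'$. It gives (R3) at a maximum of $\tilde d$, where $g=0$. The angle condition persists because $A^C\nu+(\nu')^{1/4}\le\nu^{1/4}$.

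**Step 2: Convergence.** Iterate Step 1, restarting and rescaling at each terminal time, with $\nu_{j+1}=\nu_j^{1+c_0\delta/2}$. By (2.5) and the strong Markov property, all rescaled paths are good with probability $1-o(1)$.

On this event the scales $s_j$ tend to zero, so the terminal times increase to $T$. In the original variables, the sets $Z_j$ are nested and have a common point $\zeta_*$. In step $j$ the frame at $\zeta_*$ rotates by at most $A_j^C\nu_j$, and its origin moves by at most $A_j^C\nu_js_j$. These frames therefore converge to a frame $(x_*,E)$.

Throughout step $j$ we have $\rho_t\ge A_j^{-C}s_j$, so the distance from the current origin to $x_*$ is $o(\rho_t)$. Lemma 7(1) and (2.14), together with $\ell_j/\Gamma_j\to\infty$, prove (1.2). ∎

It remains to reach a regular body. The probability of doing so must be bounded below however long the initial body is.

**Lemma 11.** *Let $k$ be admissible and $M\ge1$. There are $\Lambda,p>0$ such that, if in some frame*
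$$B_1+D_\Lambda\subset K_0\subset\{|y|\le M\}, \tag{2.15}$$
*then the solution is of type $k$ with probability at least $p$.*

*Proof.* Take $s>0$ small, put $\epsilon=s^4$, and then take $\Lambda$ large. We prescribe the noise on three consecutive time intervals. Each prescription has positive probability, independently of $K_0$ and $\Lambda$. Constants in this proof may depend on $\delta$.

**Step 1: Expansion.** Require $\xi$ to reach $M/\epsilon$ before time $1/(8n)$ and before reaching $-\frac14$. Stop when it does, and rescale by $\epsilon/M$. Comparison with balls and (2.2) give a body $K$ with
$$B_1+D_{\Lambda\epsilon/M}\subset K\subset\{|y|\le1+\epsilon\}.$$

**Step 2: Smoothing.** Let $\hat K$ be the deterministic mean curvature flow of $K$ at time $t_2=1/(16n)$, with signed distance $\hat d$. It lies in the cylinder of radius
$$r_2=\sqrt{(1+\epsilon)^2-2kt_2}.$$
For large $\Lambda$, Lemma 5 with $P=0$ gives $\hat d(0,z)\ge r_2-3\epsilon$ for $|z|\le1$.

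Let $m(\zeta)$ be $r_2$ minus the averaged support function of $\hat K\cap\{z=\zeta\}$. This function is convex and nonnegative. Put $Z=\{m\le s^2\}$, which contains $0$.

*Claim.* For $\zeta\in Z$, the boundary of $\hat K$ in $\{|z-\zeta|\le4\}$ is a graph $|y|=r_2-f(\omega,z)$, and $f\to0$ in every $C^j$ as $s\to0$, uniformly in $K$ and $\zeta$.

Suppose first that $(0,\zeta)+B_{1/2}\subset\hat K$. The flow contains this ball at all earlier times. Locally, its normal thus has a component bounded below in a fixed direction. Under this condition, the interior estimates of [EH91] bound all derivatives of the second fundamental form locally, away from time zero.

After translation by $\zeta$, any limit as $s\to0$ is therefore a smooth convex flow inside the shrinking cylinder. At time $t_2$ it touches the cylinder along the whole sphere $\{z=0\}$. By the strong maximum principle it equals the cylinder, which proves the claim for such $\zeta$.

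For small $s$, all points of $Z$ within distance one of $\zeta$ then satisfy the same ball inclusion. The inclusion holds at $0$ and $Z$ is convex, so it holds throughout $Z$. This proves the claim, and also shows that $m=s^2$ on $\partial Z$.

For $\zeta\in Z$, the difference between $r_2$ and the support function of the section is nonnegative, has average at most $s^2$, and is bounded in every $C^j$. Interpolation gives $f(\cdot,\zeta)\le Cs^{2-\kappa/2}$. Since $f\ge0$ and $D_z^2f$ is small, a second difference gives
$$f(\omega,z)\le2f(\omega,\zeta)+\tfrac1{10}|z-\zeta|^2 .$$
A boundary point at height $z'$, with $|z'-z|\le2$, has distance at least $r_2-f(\omega,z')+|z'-z|^2/4$ from $(0,z)$. Hence
$$\hat d(0,z)\ge r_2-Cs^{2-\kappa/2}-|z-\zeta|^2\qquad(|z-\zeta|\le1). \tag{2.16}$$

Now require $|\xi|\le\epsilon$ on $[0,t_2]$. Apply (A.1), taking for $K^0$ the ball $(0,\zeta)+B_{2/5}$ with the zero path; this ball survives beyond $t_2$. It follows that each of $K_{t_2}$ and $\hat K$ contains the image of the other under the homothety with center $(0,\zeta)$ and ratio $1-C\epsilon$.

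Thus the sections at $\zeta$ differ by $O(\epsilon)$, and (2.16) holds for $K_{t_2}$ on $|z-\zeta|\le\frac12$, with $2|z-\zeta|^2$ in place of $|z-\zeta|^2$. At $\zeta=0$ we have the stronger bound $d(0,z)\ge r_2-C\epsilon$.

**Step 3: Erosion.** Require $\xi$ to decrease by $r_2-s$ within time $\epsilon^2$, and stop when it first does so. By (2.2), the support function of each section decreases by at least $r_2-s$. An interior ball of radius at least $r_2-s/4$ loses at most $r_2-s+\epsilon$ of its radius.

In units of $s$, with origin $(0,\zeta)$, we obtain
$$d(0,z)\ge1-Cs^{1-\kappa/2}-2s|z|^2\qquad\big(|z|\le1/(4\sqrt s)\big).$$
The section lies in $B_{1+Cs^3}$. For $\zeta\in\partial Z$ it satisfies $\bar h\le1-s+Cs^3$. For $\zeta=0$ we have $d(0,z)\ge1-Cs^3$ on the same range of $z$.

The rescaled body is therefore $\nu$-regular with $\nu=s^{1-2\kappa/3}$. Lemma 10 completes the proof. ∎

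*Proof of Theorem 4.* **Step 1: Classification.** Let $\mathcal A$ be the event that the solution is of some type, and let $\pi(K)$ be its probability for the initial body $K$. The martingale $\mathbb P(\mathcal A\mid\mathcal F_t)$ in the Brownian filtration is continuous. It equals $\pi(K_t)$ at rational times $t<T$, and equals $\mathbf 1_{\mathcal A}$ at time $T$. Hence, almost surely,
$$\pi(K_t)\to\mathbf 1_{\mathcal A}\qquad(t\uparrow T,\ t\in\mathbb Q). \tag{2.17}$$

By John's theorem, $K_t$ lies between an ellipsoid and its concentric dilation by $n+1$. Let $a_0\le\dots\le a_n$ be the semi-axes of this ellipsoid. Choose the largest $k$ for which $\liminf a_k/a_0<\infty$ along rational $t\uparrow T$. If $k<n$, then $a_{k+1}/a_0\to\infty$.

After scaling by $2/a_0$, the body satisfies (2.15) with
$$M=2(n+1)a_k/a_0,\qquad\Lambda=a_{k+1}/a_0,$$
where $\Lambda$ is irrelevant for $k=n$. Along a sequence of times, $M$ is bounded and $\Lambda\to\infty$. Every $k$ is admissible, so Lemma 11 gives $\limsup\pi(K_t)>0$. By (2.17), $\mathcal A$ occurs almost surely.

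**Step 2: Contraction to a point.** If $K_0$ is smooth, Lemma 13 shows that each $K_t$ is an intersection of balls of one radius $R_1$, independent of $t<T$. Such a body contains, with any two points $x,x'$, the intersection of all balls of radius $R_1$ containing them. This intersection has inradius at least $|x-x'|^2/(8R_1)$. Thus
$$(\operatorname{diam}K_t)^2\le8R_1\rho_t\to0 .$$
Since $x_*\in K_t$ for $t$ near $T$, the result follows. ∎

## 3. Occurrence of singularities and the critical noise intensity

We now ask which types have positive probability. For a convex body $K$ define the symmetric matrix
$$Q(K)=\int_{S^n}h(\theta)\,\theta\otimes\theta\,d\theta .$$

**Theorem 12.**

1. *Let $0<|\alpha|<2$. Type $n$ has positive probability for every $K_0$, and this probability tends to one as $K_0\to B_1$.*
2. *Let $K_0$ be smooth, and let the least eigenvalue of $Q(K_0)$ have multiplicity $k+1$. Then type $k$ has positive probability if $0<|\alpha|<2$. If $k=0$, this holds for every $\alpha\ne0$.*
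3. *Let $|\alpha|>2$. There is $p>0$ such that, for all small $\epsilon>0$, the solution starting from the ellipsoid with semi-axes $1-\epsilon,1,\dots,1$ is of type $0$ with probability at least $p$.*

The bodies with $h=1+\epsilon|\theta_z|^2$ realize every multiplicity, arbitrarily close to the ball. Since $Q$ is continuous and Minkowski additive, multiplicity one holds on an open dense set of smooth bodies.

*Proof.* Assertion 1 follows from Lemmas 11 and 10 with $k=n$. We may therefore assume $k<n$ in assertion 2.

**Step 1: Erosion of a quadratic perturbation.** By (2.2) and comparison with balls, the flow along a linear path from $0$ to $c>-\rho$, in a time tending to zero, converges to the parallel body $\{d\ge-c\}$. By continuity and the full support of Wiener measure, any composition of such operations with flows along continuous paths is approximated with positive probability.

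Let $f_2$ be a spherical harmonic of degree two whose minimum is attained exactly on $S^n\cap E$, where $\dim E=k+1$. Then $f_2-\min f_2\ge c_1|\theta_z|^2$ for some $c_1>0$. Suppose that, up to translation and scaling,
$$h=1+q(f_2+g),\qquad\|g\|_\infty\le\eta/4, \tag{3.1}$$
with $q,\eta>0$ small. An inner parallel body, scaled by $1/q$, is
$$\{x:\ x\cdot\theta\le\eta+f_2(\theta)-\min f_2+g(\theta)\ \text{ for all }\theta\}.$$
It contains $B_{\eta/2}+D_{\sqrt{c_1\eta}}$ and lies in $\{|y|\le5\eta/4\}$. For small $\eta$, this body and all nearby bodies satisfy (2.15) with $M=3$, after scaling.

Thus (3.1) implies that type $k$ has positive probability, provided $k$ is admissible. For fixed $f_2$ and $\eta$, the lower bound is uniform when $q$ is bounded away from zero.

**Step 2: Proof of assertion 2.** Let $f$ be the support function of $K_0$. Taking the outer parallel body at distance $1/\epsilon$ and rescaling gives $h=1+\epsilon f$. Now use the path $\xi_t=nt$, for which the unit ball is stationary. Smooth dependence of classical solutions on their initial data gives
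$$h_S=1+\epsilon e^{S(\Delta+n)}f+O_S(\epsilon^2).$$
The components of degree zero and one change only the scale and position. The degree two component $f_2$ of $f$ is a positive multiple of $\theta\cdot Q\theta$, up to an additive constant. It is multiplied by $e^{-(n+2)S}$, and higher components decay faster. Taking first $S$ large and then $\epsilon$ small gives (3.1) with arbitrarily small $\eta$. Step 1 applies.

**Step 3: Proof of assertion 3.** Put $f_2=\frac12\big(\frac1{n+1}-\theta_1^2\big)$. Translate and scale each body so that $h$ has average one and no component of degree one. Let $q$ be the coefficient of $f_2$ in $h$. We propagate the condition
$$\|h-1-qf_2\|_\infty\le q^{1+\kappa}, \tag{3.2}$$
which holds for the given ellipsoids with $q\sim2\epsilon$.

Use the parameters of Section 2 with $k=n$ and $\nu=q$, and let $\xi$ be good. The function $v=r-h$ satisfies $|v|\le2\nu J$ by comparison with balls. Moreover,
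$$\partial_tv=\operatorname{tr}\big((r-v)I-\nabla^2v\big)^{-1}-n/r .$$
By convexity, $\partial_tv\ge\mathcal Lv$. By monotonicity and Taylor expansion, $v$ satisfies (2.8). The proof of Lemma 8 therefore applies to $v$ in place of $\phi$.

On $[0,t_*]$, inequality (2.8) allows comparison of $v$ with
$$-qe^{-(n+2)\tau}f_2\pm2Jq^{1+\kappa}(1+t).$$
Thus $\psi(t_*)=-qe^{-(n+2)\tau(t_*)}f_2+O(q^{1+\kappa})$. At time $t_1$ it follows that, up to translation,
$$h=r_1+a_0+e^{-(n+2)L}\big(qf_2+O(q^{1+\kappa})\big)+O(q^{1+\gamma}),\qquad|a_0|\le A^Cq .$$
After normalization, the new coefficient $q'$ satisfies
$$(2\Gamma)^{-1}A^{\alpha^2/2-2}\le q'/q\le2\Gamma A^{\alpha^2/2-2},$$
and the remainder is at most $Cq^\kappa q'$. Since $|\alpha|>2$, there is $c>0$ with
$$q^{1-c}\le q'\le q^{1/2}.$$
Hence $Cq^\kappa\le(q')^\kappa$ for small $q$, and (3.2) persists.

Fix $q_0>0$ small and iterate until $q\ge q_0$. The probabilities in (2.5) sum to at most $\frac12$, independently of the initial value of $q$. With probability at least $\frac12$ we thus reach (3.2) with $q\in[q_0,q_0^{1/2}]$. This is (3.1) with $k=0$ and $\eta=4q_0^{\kappa/2}$. Step 1 gives a lower bound for the probability of type $0$ which does not depend on $\epsilon$. ∎

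## Appendix A. Construction of the convex flow

We call $(K,\xi)$ a *pair* if $K$ is a convex body and $\xi$ is a continuous path starting at zero. Superscripts label pairs and their solutions.

**Lemma 13.** *Every pair has a unique solution in the sense of Definition 1. The map $(K,\xi,t)\mapsto K_t$ is continuous on the open set $\{t<T\}$. Solutions depend only on the past of $\xi$, satisfy the flow property, parabolic scaling and (2.2), and preserve inclusions.*

*If $K_0$ is smooth with principal radii at most $R_0$, then $K_t$ is an intersection of balls of radius $R_0+\max_{[0,t]}\xi$.*

*Finally, let $c_1>c_2\ge0$ and $\lambda=2\epsilon/(c_1-c_2)\le1$. Suppose that three pairs satisfy*
$$K^0+B_{c_1}\subset K^2,\quad\xi^0\le\xi^2+c_2,\qquad K^1\subset K^2+B_\epsilon,\quad\xi^1\le\xi^2+\epsilon .$$
*Then, for $t<\min(T^0,T^1)$,*
$$(1-\lambda)K^1_t+\lambda K^0_t\subset K^2_t. \tag{A.1}$$

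*Proof.* **Step 1: Smooth data.** A classical solution exists for a short time. Its Weingarten map $\mathcal W$ satisfies
$$\partial_t\mathcal W=\Delta\mathcal W+|\mathcal W|^2\mathcal W-\dot\xi\,\mathcal W^2 .$$
The maximum principle for the least eigenvalue gives $R[h_t]\le R_0+\xi_t$. This implies the assertion on intersections of balls.

To bound the curvature we use the argument of Tso [Tso85a]. Suppose $B_{2a}\subset K_t$ on a bounded time interval. With $\mathcal Mv=\operatorname{tr}(R^{-2}R[v])$,
$$(\partial_t-\mathcal M)H=-|\mathcal W|^2\dot\xi,\qquad(\partial_t-\mathcal M)(h-a)=-2H+\dot\xi+a|\mathcal W|^2 .$$
Since $H^2/n\le|\mathcal W|^2\le H^2$, the maximum $w$ of $H/(h-a)$ satisfies
$$\dot w\le-a^2w^3/n+C(1+w^2),$$
where $C$ may depend on the data. Thus $H$ is bounded.

The equation is now uniformly parabolic and concave in $\nabla^2h$. Krylov's $C^{2,\gamma'}$ estimate for such equations [Kry87] and Schauder estimates continue the solution. By comparison with balls, a finite lifetime therefore forces $\rho_t\to0$.

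**Step 2: Comparison of different paths.** Let $h$ be a classical solution driven by $\xi$. Suppose that $R[g]>0$ and
$$\partial_tg\le-\operatorname{tr}R[g]^{-1}+\dot\xi',\qquad g_0+c\le h_0,\qquad\xi'\le\xi+c,$$
with $\xi'_0=0$. Adding the nonnegative function $c+\xi-\xi'$ to $g$ increases $R[g]$, and so produces a subsolution of (2.1). The maximum principle gives $g\le h$. By Step 1, $h$ exists as long as $g$ does.

The function $R\mapsto\operatorname{tr}R^{-1}$ is convex. Hence $g=(1-\lambda)h^1+\lambda h^0$ satisfies the differential inequality with $\xi'=(1-\lambda)\xi^1+\lambda\xi^0$. The other two conditions hold for $h=h^2$ and $c=\epsilon+\lambda c_2$. This proves (A.1) for smooth data.

**Step 3: General data.** Let $T$ be the supremum of the times $t$ for which there is a smooth pair living beyond $t$ with
$$K^0+B_{c_1}\subset K,\qquad\xi^0\le\xi+c_2\ \text{ on }[0,t],\qquad c_1>c_2\ge0 .$$
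Small balls show that $T>0$. These conditions persist, with a smaller margin, under perturbation of $(K,\xi)$.

By Step 2, smooth approximations of $(K,\xi)$ exist on each compact subinterval of $[0,T)$, and their solutions contain $K^0_t$. By (A.1) and (2.2), they form a Cauchy sequence. The same estimate gives independence of the approximation and continuity in the data.

Suppose $T<\infty$ and $\rho_{t_i}\ge3a>0$ along a sequence $t_i\uparrow T$. Take $t_i$ close to $T$, and a smooth pair as above which is sufficiently close to $(K,\xi)$. At time $t_i$ its solution contains a ball of radius $2a$. By continuity of $\xi$ this ball survives beyond $T$, contradicting the definition of $T$. Hence $\rho_t\to0$.

Uniqueness follows from Definition 1, and the remaining properties pass to the limit. ∎

## Appendix B. An oscillation estimate

The following lemma is a version of the Harnack inequality for flat solutions in [Sav07, Wan13]. We give a proof because the coefficients are rough in time. Let $Q_s$ denote backward parabolic cylinders of radius $s$ with a fixed top center in $S^k\times\mathbb R^{n-k}\times\mathbb R$. For a measurable function $r(t)\in[\frac13,3]$ write
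$$a:N=r^{-2}\operatorname{tr}_\omega N+\operatorname{tr}_zN .$$

**Lemma 14.** *There are $\gamma_0\in(0,1)$ and $m_*,C>0$, depending only on $n$, with the following property. Let $v$ be smooth on $Q_s$, with $s\le1$ and $|v|\le m\le m_*$. Let $\Xi\ge1$, and suppose that:*

- *(a) $\partial_tv\ge a:\nabla^2v-\Xi m$ everywhere;*
- *(b) $\partial_tv\le a:N+\Xi m$ whenever $\nabla^2v\le N$ and $|N|+|\nabla v|\le m^{1/2}$.*

*Then*
$$\operatorname{osc}_{Q_\lambda}v\le C\Xi m(\lambda/s)^{\gamma_0}\qquad(m^{1/5}\le\lambda\le s).$$

*Proof.* We use two classical facts in Euclidean coordinates.

The first is the Krylov–Tso inequality [Kry87, Tso85b]. If $w\le0$ on the parabolic boundary of $Q_1$, then
$$(\sup w^+)^{n+1}\le C\int_G|\partial_tw\,\det D^2w|,$$
where $G$ is the set on which $w>0$, $\partial_tw\ge0$, $D^2w\le0$ and $|Dw|\le\sup w$.

The second is the weak Harnack inequality [KS80]. Let $v\ge0$ on $Q_2$ be a supersolution, up to an error $\epsilon_1$, of a uniformly parabolic linear equation with bounded measurable coefficients. If $|\{v>\frac12\}\cap Q_1|\ge\mu$, then $v\ge c-C\epsilon_1$ on $Q_{\lambda_0}$. The positive constants $c,C,\lambda_0$ depend only on $\mu$, the dimension and the bounds on the coefficients.

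**Step 1: One scale.** Use normal coordinates and rescale a cylinder to $Q_2$. The Christoffel symbols contribute only bounded first order terms. Suppose that $0\le v\le1$, that the errors in (a) and (b) are at most $\epsilon_1$, and that (b) holds for $|N|+|\nabla v|\le\Theta$. Here $\Theta$ is large and $\epsilon_1$ is small, both depending only on $n$.

Apply the first fact to $w=v-\frac12(1+|x|^2-t)$. On $G$ we have
$$v>\tfrac12,\qquad\partial_tv\ge-\tfrac12,\qquad|\nabla v|\le C,\qquad\nabla^2v\le C .$$
Let $N$ be obtained from $\nabla^2v$ by raising all eigenvalues below $-\Theta/(2n)$ to that value. If any eigenvalue were raised, (b) would contradict $\partial_tv\ge-\frac12$. Thus $|\nabla^2v|+|\partial_tv|\le C$ on $G$, and
$$(\sup w^+)^{n+1}\le C\,|\{v>\tfrac12\}\cap Q_1| .$$
If this measure is at most a small constant $\mu$, then $v\le\frac34$ on $Q_{1/4}$. Otherwise, (a) and the second fact give $v\ge c/2$ on $Q_{\lambda_0}$. In either case the oscillation decreases by a fixed factor $\vartheta<1$ when the radius decreases by a fixed factor $\lambda_1$. We may assume $\vartheta\ge\lambda_1$.

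**Step 2: Iteration.** We show that the oscillation on $Q_{s\lambda_1^j}$ is at most $O_j=C\Xi m\vartheta^j$, as long as the radius is at least $m^{1/5}$. The inductive step is trivial if $O_{j+1}\ge2m$.

Otherwise, rescale the cylinder and divide $v$ by $O_j$. The errors become at most $1/C$. The restriction in (b) permits $|N|+|\nabla v|\le\Theta$ after rescaling, because
$$4\Theta O_jm^{-2/5}\le8\Theta\vartheta^{-1}m^{3/5}\le m^{1/2}$$
for small $m_*$. Step 1 completes the induction. ∎
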